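\documentclass[11pt,a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qn}[1]{[\![#1]\!]}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\argmin}{arg\,min}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{\large\bfseries The Universality Class of the Donoho--Tanner Phase Transition\\ and its Application to Noise-Blind Compressed Sensing}
\author{Claude}
\date{Autonomous unpublished manuscript}

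\begin{document}
\maketitle

\begin{abstract}
We determine when $\ell_1$-minimization with an $m\times N$ matrix of centered i.i.d.\ entries has the same phase transitions as with a Gaussian matrix, in the regime $m/N\to\delta\in(0,1)$. This happens for all $\delta$ if and only if the entries satisfy the central limit theorem. In particular, finite variance suffices. The result covers the recovery of a fixed vector, for which earlier work required more than four moments. It also covers uniform recovery, that is, the neighborliness of the polytope spanned by the columns, and this appears to be new even for random signs. For entries that do not satisfy the central limit theorem, even the order of the sample complexity is suboptimal.

Both positive statements follow from one principle: no $\ell_1$-Lipschitz optimization problem over the null space distinguishes the matrix from a Gaussian one. We further show that the noise-blind $\ell_1$-decoder is stable and robust in the whole region below the Gaussian threshold.
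\end{abstract}

\section{Introduction}

\subsection{Random polytopes}
Let $A$ be an $m\times N$ matrix, $m<N$, whose entries are independent copies of a random variable $X$. The convex hull of its columns and their negatives is the image $AB_1^N$ of the cross-polytope $B_1^N$. We are interested in which faces of $B_1^N$ survive as faces of this random polytope.

The question has an equivalent form in terms of the decoder
\begin{equation}\label{eq:bp}
\Delta(y)=\argmin_{z\in\R^N}\|z\|_1\quad\text{subject to}\quad Az=y .
\end{equation}
We say that $x$ is \emph{recovered} if it is the unique minimizer for $y=Ax$. This depends only on the sign pattern of $x$, and it means that the face of $B_1^N$ with this sign pattern survives. The largest $s$ for which all $s$-sparse vectors are recovered is the \emph{neighborliness} $s(A)$ of the polytope: any $s(A)$ of its $2N$ vertices span a face, provided no two are antipodal \cite{Donoho06}.

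For Gaussian matrices, the survival of a face undergoes a phase transition, which was found by Donoho and Tanner. With $g$ a standard normal variable, put
\begin{equation}\label{eq:Psi}
\Psi_t(\rho)=\rho(1+t^2)+(1-\rho)\,\E(|g|-t)_+^2,\qquad \Psi(\rho)=\min_{t\ge0}\Psi_t(\rho).
\end{equation}

\begin{theorem}[\cite{Donoho06,DT09a,Stojnic09,ALMT14}]\label{thm:gauss}
Let $G$ be an $m\times N$ standard Gaussian matrix with $m/N\to\delta\in(0,1)$.
\begin{enumerate}
\item[(a)] Let $x$ be a fixed vector with $s$ nonzero entries, where $s/N\to\rho\in(0,1)$. The probability that $x$ is recovered tends to $1$ if $\delta>\Psi(\rho)$ and to $0$ if $\delta<\Psi(\rho)$.
\item[(b)] With probability tending to $1$, $s(G)\ge c\,m/\log(e/\delta)$, where $c>0$ is an absolute constant.
\end{enumerate}
\end{theorem}

The boundary in (a) is called the \emph{weak} threshold, and $s(G)$ is called the \emph{strong} threshold. Donoho and Tanner \cite{DT09b} observed the weak threshold experimentally for many non-Gaussian matrices and asked for a characterization of its universality class. Bayati, Lelarge and Montanari \cite{BLM15} proved universality for sub-Gaussian entries that have a Gaussian component. The weakest moment assumption we know of is due to Oymak and Tropp.

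\begin{theorem}[\cite{OT18}]\label{thm:OT}
Theorem~\ref{thm:gauss}(a) remains true for independent, symmetric, unit variance entries with bounded moments of some order $p>4$.
\end{theorem}

Related results for regularized estimators can be found in \cite{KM11,MS22,HS23}. The failure half of the argument in \cite{OT18} requires convexity, whereas uniform recovery is a nonconvex condition on the null space. For the strong threshold, that work gives a lower bound in terms of a Gaussian width, but no matching upper bound. We are not aware of a proof that $s(A)/s(G)\to1$ even for random signs, nor of a necessary and sufficient condition for universality of either threshold.

\subsection{Heavy tails and unknown noise in compressive sensing}
A second line of work gives up the exact constant and asks for which $X$ uniform recovery holds at the optimal order $s\asymp m/\log(eN/m)$. Lecu\'e and Mendelson \cite{LM17}, see also \cite{DLR18}, showed that about $\log N$ well-behaved moments suffice. They also showed that this is almost necessary if $N$ may be much larger than $m$.

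For noisy data $y=Ax+w$, the decoder \eqref{eq:bp} has the advantage of being \emph{noise-blind}: it needs no estimate of the size of $w$. Its robustness rests on the \emph{quotient property}, which says that $AB_1^N$ contains a large ball \cite{Woj10,DPW09}. Krahmer, K\"ummerle and Rauhut \cite{KKR18} established this property for heavy-tailed entries. Under $\log N$ moments they deduced that
\begin{equation}\label{eq:kkr}
\Big\|x-\Delta(Ax+w)\Big\|_2\le C\Big(\frac{\sigma_s(x)_1}{\sqrt s}+\|w\|\Big)\qquad\text{for } s\le \frac{c\,m}{\log(eN/m)} .
\end{equation}
Here $A$ is normalized by $1/\sqrt m$, $\sigma_s(x)_1$ is the $\ell_1$-error of best $s$-term approximation, and $\|w\|$ is the Euclidean norm or a clipped version of it. The quotient property was later obtained under much weaker assumptions \cite{GLT20,GKKMR22}. In all these results the constant $c$ depends on the distribution and is unrelated to the Gaussian threshold. They leave open whether heavy tails cost any measurements at all.

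\subsection{Outline and contribution of this paper}
We answer these questions for centered i.i.d.\ entries in the proportional regime. Theorem~\ref{thm:univ} shows that if $X$ satisfies the central limit theorem, then $\ker A$ behaves like $\ker G$ in every $\ell_1$-Lipschitz optimization problem, convex or not. Hence the weak and the strong threshold are universal (Corollary~\ref{cor:thresholds}). Theorem~\ref{thm:converse} shows that every other distribution is suboptimal even in order. Together they characterize the universality class (Corollary~\ref{cor:class}). Theorem~\ref{thm:robust} extends \eqref{eq:kkr} to all finite-variance entries and up to the exact threshold.

The results are stated in Section~\ref{sec:main} and proved in Section~\ref{sec:proofs}. We use Lindeberg's exchange method for a soft minimum \cite{Cha06,KM11}. The idea of treating the few large coordinates of a vector by a union bound, and exchanging only the remaining columns, is taken from \cite{OT18}. The small-ball argument follows \cite{LM17}.

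Three further ingredients remove the moment and convexity assumptions. We measure residuals by a bounded loss, which concentrates exponentially whatever the tails are. We compare directly with the Gaussian null space instead of a Gaussian width. Finally, we turn approximate null vectors into exact ones by a quotient property that holds even for infinite variance.

\subsection{Notation}
Throughout, $\delta\in(0,1)$ is fixed, $N\to\infty$ and $m/N\to\delta$. \emph{With high probability} (w.h.p.) means with probability tending to $1$. We write $[N]=\{1,\dots,N\}$ and $t_+=\max\{t,0\}$. The vector $v_J$ agrees with $v$ on $J$ and vanishes elsewhere, and $A_J$ is the submatrix formed by the columns in $J$. The numbers $v_1^*\ge v_2^*\ge\dots$ are the absolute values of the entries of $v$ in decreasing order. The all-ones vector is $\one$, the Hilbert--Schmidt norm is $\|\cdot\|_{HS}$, and $G$ is always an $m\times N$ matrix with i.i.d.\ centered Gaussian entries.

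\section{Main results}\label{sec:main}
We assume that $X$ is not constant, and that $\E X=0$ if $X$ is integrable. No symmetry is assumed.

\begin{definition}
$X$ is a \emph{CLT variable} if there are numbers $b_n>0$ such that $(X_1+\dots+X_n)/b_n$ converges in distribution to a standard normal variable, where the $X_j$ are independent copies of $X$.
\end{definition}

By classical results \cite[Section XVII.5]{Feller}, this is equivalent to
\begin{equation}\label{eq:levy}
\lim_{t\to\infty}\frac{t^2\,\Pro(|X|>t)}{\E X^2 1_{\{|X|\le t\}}}=0,
\end{equation}
and then $b_n$ is regularly varying with index $1/2$. Every centered variable of finite variance is a CLT variable.

\subsection{Null spaces and polytope geometry}
Let $\mathcal L_N$ be the set of functions $f\colon B_1^N\to\R$ that are $1$-Lipschitz for the $\ell_1$-norm, and put
\[
M_f(A)=\max\{f(v): v\in B_1^N,\ Av=0\}.
\]

\begin{theorem}\label{thm:univ}
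If $X$ is a CLT variable, then for every $\eps>0$,
\[
\lim_{N\to\infty}\ \sup_{f\in\mathcal L_N}\Pro\big(|M_f(A)-\E M_f(G)|>\eps\big)=0 .
\]
\end{theorem}

To apply this to sparse recovery, let $\chi\in\{-1,0,1\}^N$ be a sign pattern with support $S$ and set
\[
d_\chi(v)=\|v_{S^c}\|_1-\langle\chi,v\rangle=\|v\|_1-2\sum_j(\chi_jv_j)_+ .
\]
If $\sign x=\chi$, then
\begin{equation}\label{eq:descent}
\|x-v\|_1\ge\|x\|_1+d_\chi(v),
\end{equation}
with equality for all sufficiently small $v$.

\begin{definition}
The \emph{null space constant} of $A$ for a nonempty family $\cS$ of sign patterns is
\[
\kappa_\cS(A)=\max\Big\{\sum_j(\chi_jv_j)_+ :\ \chi\in\cS,\ v\in B_1^N,\ Av=0\Big\}.
\]
We write $\kappa_s$ if $\cS$ consists of all patterns with at most $s$ nonzero entries.
\end{definition}

By \eqref{eq:descent}, all vectors with sign pattern in $\cS$ are recovered if and only if $\kappa_\cS(A)<1/2$. Since $\kappa_\cS=M_f$ for some $f\in\mathcal L_N$, Theorem~\ref{thm:univ} applies to every sparsity model that is described by sign patterns. We spell out the two extreme cases. Let
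\[
s_N=\max\{s:\E\kappa_s(G)<1/2\}.
\]

\begin{corollary}\label{cor:thresholds}
Let $X$ be a CLT variable.
\begin{enumerate}
\item[(a)] The weak threshold is universal: Theorem~\ref{thm:gauss}(a) holds with $A$ in place of $G$.
\item[(b)] The strong threshold is universal: $(s(A)-s_N)/N\to0$ in probability. In particular, $s(A)/s(G)\to1$ in probability.
\end{enumerate}
\end{corollary}

The assumption on $X$ cannot be weakened.

\begin{theorem}\label{thm:converse}
Suppose that $X$ is not a CLT variable. For every sufficiently small $\delta>0$ there is a sequence $N\to\infty$ along which the following holds with $m=\lfloor\delta N\rfloor$ and $s=\lfloor\delta^{1/3}m\rfloor$. With high probability, a vector with support $[s]$ and independent uniform signs is not recovered. In particular, $s(A)<\delta^{1/3}m$.
\end{theorem}

\begin{corollary}\label{cor:class}
The following are equivalent.
\begin{enumerate}
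\item[(i)] $X$ is a CLT variable.
\item[(ii)] For every $\delta$, the conclusion of Theorem~\ref{thm:univ} holds.
\item[(iii)] For every $\delta$, Theorem~\ref{thm:gauss}(a) holds with $A$ in place of $G$.
\item[(iv)] For every $\delta$, $s(A)/s(G)\to1$ in probability.
\item[(v)] There is $c>0$ such that for every $\delta$, w.h.p.\ $s(A)\ge c\,m/\log(e/\delta)$.
\end{enumerate}
\end{corollary}

Thus a distribution that achieves the optimal order of sample complexity automatically achieves the exact Gaussian constant.

\begin{remark}
We do not compute $s_N$, and we do not show that $s_N/N$ converges. Corollary~\ref{cor:thresholds}(b) says that this is a question about Gaussian matrices only, and it transfers every asymptotic Gaussian bound, such as those of \cite{Donoho06,Stojnic09}, to all CLT variables. The restriction to fixed $\delta$ matters: if $N$ grows quickly with $m$, more moments are necessary \cite{LM17}.
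\end{remark}

\subsection{Robustness of noise-blind compressed sensing}
For a family $\cS$ of sign patterns, let $\sigma_\cS(x)_1=\inf\{\|x-x'\|_1:\sign x'\in\cS\}$. If the minimizer in \eqref{eq:bp} is not unique, $\Delta(y)$ denotes any minimizer.

\begin{theorem}\label{thm:robust}
Let $X$ be a CLT variable, and let $\cS=\cS_N$ be families of sign patterns with $\limsup\E\kappa_\cS(G)<1/2$. There is a constant $C$, depending only on $X$, $\delta$ and this limit superior, such that w.h.p.\ the following holds for all $x\in\R^N$ and $w\in\R^m$.
\begin{enumerate}
\item[(a)] If $\E X^2=1$ and $A$ is normalized by $1/\sqrt m$, then
\[
\|x-\Delta(Ax+w)\|_2\le C\Big(\frac{\sigma_\cS(x)_1}{\sqrt m}+\|w\|_2\Big).
\]
\item[(b)] In general, if $A$ is normalized by $1/b_N$, then
\[
\|x-\Delta(Ax+w)\|_1\le C\big(\sigma_\cS(x)_1+N^{3/4}\|w\|_4\big).
\]
\end{enumerate}
The hypothesis holds for the family of all $s$-sparse patterns if $s\le s_N-\eps N$ with $\eps>0$ fixed. It holds for a single pattern with $s/N\to\rho\in(0,1)$ if $\delta>\Psi(\rho)$.
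\end{theorem}

By Corollary~\ref{cor:thresholds}, both ranges are sharp: beyond them, recovery fails even without noise.

\begin{example}
\begin{enumerate}
\item[(i)] Random signs, ternary variables, Weibull variables of any shape and centered log-normal variables all have finite variance. Their polytopes are asymptotically exactly as neighborly as the Gaussian polytope.
\item[(ii)] A Student-$t$ variable with $d$ degrees of freedom satisfies \eqref{eq:levy} if and only if $d\ge2$. Note that the variance is infinite for $d=2$. By comparison, Theorem~\ref{thm:OT} needs $d>4$, and \eqref{eq:kkr} was obtained in \cite{KKR18} for $d\ge2\log N$.
\item[(iii)] Cauchy variables, and all symmetric $\alpha$-stable variables with $\alpha<2$, lie outside the universality class.
\end{enumerate}
\end{example}

\section{Proof of universality and of the robustness of noise-blind $\ell_1$-minimization}\label{sec:proofs}
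In Sections~\ref{sec:prelim}--\ref{sec:proofuniv}, $X$ is a CLT variable, $N$ is sufficiently large, and $c,C,c_0,c_1,\dots$ are positive constants depending only on $X$ and $\delta$. For a vector $v$ of any length at most $N$ we use the normalized norms
\[
|v|_q=\Big(\frac1N\sum_j|v_j|^q\Big)^{1/q},
\]
so that $|v|_1\le|v|_2\le|v|_4$. The entries of $G$ have variance $1/N$ from now on.

\subsection{Preliminary lemmas}\label{sec:prelim}
We first separate the large entries of $A$ from the rest.

\begin{lemma}\label{lem:trunc}
There are numbers $\tilde b_N=(1+o(1))b_N$, $\tau_N\to0$ and $\nu_N=o(1/N)$ such that, on a suitable probability space,
\begin{equation}\label{eq:dec}
A/\tilde b_N=B+\nu_N\one\one^T+R .
\end{equation}
Here $B$ has i.i.d.\ centered entries of variance $1/N$ that are bounded by $\tau_N$. The matrix $R$ is supported on a random set $\Omega\subset[m]\times[N]$ that is independent of $B$ and satisfies $\E|\Omega|=o(N)$.
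\end{lemma}

\begin{proof}
Let $\xi=X/b_N$. By the criterion for normal convergence \cite[Theorem 5.15]{Kallenberg}, we have $N\Pro(|\xi|>t)\to0$ for every $t>0$, and moreover
\[
N\,\E\xi1_{\{|\xi|\le1\}}\to0,\qquad N\Var(\xi1_{\{|\xi|\le1\}})\to1 .
\]
Choose $t_N\to0$ so slowly that $N\Pro(|\xi|>t_N)\to0$. The law of $\xi$ conditioned on $|\xi|\le t_N$ then has mean $o(1/N)$ and variance $(1+o(1))/N$.

Let $\Omega$ be the set of positions where $A/b_N$ exceeds $t_N$ in absolute value, and resample these entries independently from the conditioned law. The resulting matrix has i.i.d.\ entries and is independent of $\Omega$. Centering it and multiplying by a factor $1+o(1)$ gives $B$.
\end{proof}

Rescaling does not change the null space, so from now on $A$ denotes $A/\tilde b_N$. Let $I_0$ and $J_0$ be the sets of rows and of columns that meet $\Omega$. With high probability both have size $o(N)$.

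\begin{lemma}\label{lem:op}
With high probability, for all $v\in\R^N$ and $u\in\R^m$,
\[
|Bv|_1\le6|v|_2,\qquad |(Av)_{I_0^c}|_1\le7|v|_2,\qquad |(A^Tu)_{J_0^c}|_1\le7|u|_2 .
\]
\end{lemma}

\begin{proof}
Let $Z=\sup_{|v|_2\le1}|Bv|_1$. Each row $B_i$ satisfies $\E|\langle B_i,v\rangle|\le|v|_2$. With independent random signs $\epsilon_i$, symmetrization and contraction \cite[Theorem 4.12]{LT91} give
\[
\E Z\le1+\frac4{\sqrt N}\,\E\Big\|\sum_i\epsilon_iB_i\Big\|_2\le5 .
\]
As a function of $B$, the quantity $Z$ is convex and $1$-Lipschitz for $\|\cdot\|_{HS}$. The convex Poincar\'e inequality \cite[Theorem 3.17]{BLM13} yields $\Var Z\le4\tau_N^2\to0$, so $Z\le6$ w.h.p. The same argument applies to $B^T$. The bounds for $A$ follow from \eqref{eq:dec} and $N\nu_N\to0$.
\end{proof}

Next we record the facts about Gaussian null spaces that we need. Fix $f\in\mathcal L_N$, where we may assume $f(0)=0$. All estimates below are uniform in $f$. Put
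\[
F(v)=f\Big(\frac{v}{\max\{N,\|v\|_1\}}\Big),\qquad M(E)=\sup_{v\in E}F(v),\qquad \overline M=\E M(\ker G),
\]
where $E\subset\R^N$ is a subspace. The radial retraction onto the unit ball of a normed space is $2$-Lipschitz. Therefore
\begin{equation}\label{eq:lip}
|F(v)|\le1,\qquad |F(v)-F(v')|\le2|v-v'|_1 .
\end{equation}
The supremum $M(E)$ is attained at a vector with $|v|_1\le1$, and $M(\ker A)=M_f(A)$.

With high probability all singular values of $G$ lie in $[c_2,3]$, where $c_2=(1-\sqrt\delta)/2$. Moreover, by Kashin's theorem \cite[Theorem 6.1]{Pisier89} there is $K_0=K_0(\delta)$ such that a uniformly distributed subspace $E$ of codimension at least $\delta N/2$ satisfies
\begin{equation}\label{eq:kashin}
|v|_2\le K_0|v|_1\qquad\text{for all }v\in E
\end{equation}
with probability at least $1-e^{-cN}$.

\begin{lemma}\label{lem:haar}
For every $\eps>0$ there is $\gamma_0=\gamma_0(\eps,\delta)>0$ with the following property. If $0\le k\le\gamma_0N$ and $E$ is a uniformly distributed subspace of codimension $m-k$, then $\Pro(|M(E)-\overline M|>\eps)\le e^{-\gamma_0N}$.
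\end{lemma}

\begin{proof}
Let $h(E)=\max\{F(v):v\in E,\ |v|_2\le K_0\}$. On the event \eqref{eq:kashin} we have $h(E)=M(E)$. For fixed $E_0$, the function $U\mapsto h(UE_0)$ is $2K_0$-Lipschitz on $SO(N)$ for $\|\cdot\|_{HS}$. By concentration on $SO(N)$ \cite[Theorem 5.17]{Meckes19},
\[
\Pro(|h(E)-\E h(E)|>\eps/2)\le2e^{-c\eps^2N}.
\]
Given $E$, let $E'$ be a uniformly distributed subspace of codimension $k$ in $E$. Then $E'$ is distributed as $\ker G$, so $\E h(E')=\overline M+o(1)$. Projecting a maximizer for $h(E)$ orthogonally onto $E'$ shows that
\[
0\le\E h(E)-\E h(E')\le2K_0\sqrt{k/(N-m)} .
\]
The claim follows for small $\gamma_0$.
\end{proof}

\subsection{Application of the small-ball method}
If the variance is infinite, then $\langle X,v\rangle/b_N$ is typically much smaller than $|v|_2$ for very sparse $v$. We therefore work with
\[
\qn{v}=\begin{cases}|v|_2&\text{if }\E X^2<\infty,\\ \max_l\,(l/N)^{2/3}v_l^*&\text{otherwise.}\end{cases}
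\]
In both cases,
\begin{equation}\label{eq:qn}
\qn{v}\le|v|_2,\qquad v_l^*\le(N/l)^{2/3}\qn{v},\qquad \qn{u+v}\le2\qn{u}+2\qn{v}.
\end{equation}

\begin{lemma}\label{lem:sb}
Let $\xi_1,\dots,\xi_k\in\R^n$, $n\le N$, have i.i.d.\ entries distributed as $X/\tilde b_N$. Let $E\subset\R^n$ be a fixed subspace with $\dim E\le c_1k$. With probability at least $1-e^{-c_1k}$, every $v\in E$ satisfies $|\langle\xi_i,v\rangle|\ge c_0\qn{v}$ for at least $c_0k/2$ indices $i$.
\end{lemma}

\begin{proof}
The sets $\{x:|\langle x,v\rangle|>c_0\}$ with $v\in E$ and $\qn{v}=1$ form a class of VC dimension at most $C\dim E$. By the uniform law of large numbers for VC classes, in the form of \cite[Lemma 2.3]{LM17}, it suffices to show that $\Pro(|\langle\xi_1,v\rangle|>c_0\qn{v})\ge c_0$ for every $v\ne0$.

Let $Y_j=X_j-X_j'$ be independent symmetrizations of $X$. Since $\Pro(|\sum v_jY_j|>2t)\le2\Pro(|\sum v_jX_j|>t)$, we may work with the $Y_j$. We use the contraction principle \cite[Theorem 4.4]{LT91}: for independent symmetric $\zeta_j$ and $|\alpha_j|\le1$,
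\[
\Pro\Big(\Big|\sum\alpha_j\zeta_j\Big|>t\Big)\le2\,\Pro\Big(\Big|\sum\zeta_j\Big|>t\Big).
\]
If $\E X^2<\infty$, apply it conditionally on the $|Y_j|$ to replace $Y_j$ by $Y_j1_{\{|Y_j|\le C\}}$. The Paley--Zygmund inequality then gives $\Pro(|\sum v_jY_j|>c\|v\|_2)\ge c$. This suffices, because $\tilde b_N\asymp\sqrt N$.

In the other case, let $l$ attain the maximum in $\qn{v}$. Contraction gives
\[
\Pro\Big(\Big|\sum_jv_jY_j\Big|>c\,b_lv_l^*\Big)\ge\frac12\,\Pro\big(|Y_1+\dots+Y_l|>c\,b_l\big)\ge c .
\]
The last bound holds for large $l$ by the central limit theorem, and for the finitely many remaining $l$ because $X$ is not constant. Potter's bound for regularly varying sequences \cite[Theorem 1.5.6]{BGT} gives $b_l\ge c(l/N)^{2/3}b_N$ for $1\le l\le N$. Hence $b_lv_l^*\ge c\,b_N\qn{v}$.
\end{proof}

The next lemma says that null vectors are spread out and that $A$ has a quotient property. For finite variance, part (b) also follows from Tikhomirov's theorem on the smallest singular value \cite{Tik15}.

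\begin{lemma}\label{lem:qp}
Let $r=2$ if $\E X^2<\infty$ and $r=4$ otherwise. With high probability:
\begin{enumerate}
\item[(a)] $\qn{v}\le C|v|_1$ for all $v\in\ker A$;
\item[(b)] for every $w\in\R^m$ there is $z\in\R^N$ with $Az=w$ and $|z|_2\le C|w|_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $k=\lfloor cN\rfloor$ with $c$ small. By a union bound over the $\binom Nk$ supports, the conclusion of Lemma~\ref{lem:sb} holds w.h.p.\ for the rows of $A$ and all $k$-sparse vectors. Let $v\in\ker A$, and let $S$ index its $k$ largest entries. Then $\|v_{S^c}\|_\infty\le(N/k)|v|_1$, so $|v_{S^c}|_2\le C|v|_1$. Since $|I_0|=o(N)$ and $Av_S=-Av_{S^c}$, Lemma~\ref{lem:op} gives
\[
c\qn{v_S}\le|(Av_S)_{I_0^c}|_1\le7|v_{S^c}|_2 .
\]
Now use \eqref{eq:qn}.

(b) Write $A=[A_1,A_2]$, where $A_1$ has $\lfloor(1+\delta)N/2\rfloor$ columns. The corresponding block of $B$ satisfies Lindeberg's condition, so its squared singular values follow a Marchenko--Pastur law \cite[Theorem 3.10]{BS10}. This law is supported away from zero, since $\delta<(1+\delta)/2$. The block differs from $A_1$ by a matrix of rank at most $|\Omega|+1=o(N)$.

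Hence there is $c_3>0$ such that w.h.p.\ the left singular vectors of $A_1$ with singular value less than $c_3$ span a subspace $U\subset\R^m$ of dimension $o(N)$. As $U$ is independent of $A_2$, Lemma~\ref{lem:sb} applies to $U$ and the columns of $A_2$.

Decompose $u\in\R^m$ as $u'+u''$ with $u'\in U$ and $u''\perp U$. Then $c_3|u''|_2\le|A^Tu|_2$. Since $|J_0|=o(N)$, Lemmas~\ref{lem:sb} and~\ref{lem:op} give
\[
c\qn{u'}\le|(A^Tu')_{J_0^c}|_1\le|A^Tu|_1+7|u''|_2\le C|A^Tu|_2 .
\]
Thus $\qn{u}\le C|A^Tu|_2$ for all $u$. In particular, $AA^T$ is invertible.

By H\"older's inequality, $\langle u,w\rangle\le CN\qn{u}\,|w|_r$. For $r=4$ this uses $\sum_{l\le N}(N/l)^{8/9}\le9N$. Take $u=(AA^T)^{-1}w$ and $z=A^Tu$. Then $Az=w$ and $N|z|_2^2=\langle u,w\rangle\le CN|z|_2|w|_r$.
\end{proof}

\subsection{Application of the exchange method}
Let $\psi(t)=t^2/(1+t^2)$, so that $0\le\psi(t)\le\min\{1,|t|\}$. For $\theta,\eta\in(0,1)$ consider the grid
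\[
\Gamma=(\eta\mathbb Z)^N\cap[-1/\theta,1/\theta]^N .
\]
For an $m\times N$ matrix $W$, a nonempty set $T\subset\Gamma$ and $y\in\R^m$, put
\[
L_1(W;T,y)=\min_{v\in T}\frac1N\sum_{i=1}^m\psi\big((Wv-y)_i\big),\qquad L_2(W;T)=\min_{v\in T}|Wv|_4^4 .
\]

\begin{lemma}\label{lem:lind}
For fixed $\theta$ and $\eta$, the differences $\E L_1(B;T,y)-\E L_1(G;T,y)$ and $\E L_2(B;T)-\E L_2(G;T)$ tend to $0$, uniformly in $T$ and $y$.
\end{lemma}

\begin{proof}
Let $\varphi=\psi$ in the first case. In the second case let $\varphi(t)=t^4$ and $y=0$. In both cases the first three derivatives of $\varphi$ are bounded in absolute value by $C(1+\varphi)$. For $\beta>0$ put
\[
H(v)=\sum_i\varphi\big((Wv-y)_i\big),\qquad \Phi(W)=-\frac1\beta\log\sum_{v\in T}e^{-\beta H(v)} .
\]
Then $|\Phi-\min_TH|\le N\beta^{-1}\log(1+2/(\theta\eta))$. It therefore suffices to show $\E\Phi(B)-\E\Phi(G)=o(N)$ for each fixed $\beta$. In this proof, $C$ may depend on $\beta$ and $\theta$.

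We replace the entries of $B$ by those of $G$ one at a time. Regard $\Phi$ as a function of the entry $t=W_{ij}$, and write $(Wv-y)_i=z_v+tv_j$. Let $\langle\cdot\rangle$ be the average over $T$ with weights proportional to $e^{-\beta H}$. Let $\langle\cdot\rangle_0$ be the same average with the $i$-th term omitted from $H$. Then
\[
\Phi'''=\langle H'''\rangle-3\beta\big(\langle H'H''\rangle-\langle H'\rangle\langle H''\rangle\big)+\beta^2\big\langle(H'-\langle H'\rangle)^3\big\rangle .
\]
Since $|v_j|\le1/\theta$, we obtain
\[
|\Phi'''(t)|\le C\big\langle(1+\varphi(z_v+tv_j))^3\big\rangle\le C\big\langle(1+\varphi(z_v+tv_j))^3\big\rangle_0 .
\]
The second step is Chebyshev's association inequality: $\langle\cdot\rangle$ arises from $\langle\cdot\rangle_0$ by reweighting with $e^{-\beta\varphi}$, which is a decreasing function of $\varphi$.

For $\varphi=\psi$ the right-hand side is bounded. For $\varphi(t)=t^4$ it is at most $C(1+\langle z_v^{12}\rangle_0+t^{12})$. The average $\langle\cdot\rangle_0$ is independent of row $i$. The entries of that row are independent and centered, with variance $1/N$ and twelfth moment at most $C/N$. Rosenthal's inequality thus gives $\E\langle z_v^{12}\rangle_0\le C$.

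Expand $\Phi$ to second order at $t=0$. The first two moments of $B_{ij}$ and $G_{ij}$ agree, so one replacement changes $\E\Phi$ by at most
\[
C\,\E\big[|B_{ij}|^3(1+B_{ij}^{12})+|G_{ij}|^3(1+G_{ij}^{12})\big]\le C(\tau_N+N^{-1/2})/N .
\]
Summing over the $mN$ entries gives $o(N)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:univ}}\label{sec:proofuniv}
Fix $\eps\in(0,1)$. We prove the two inequalities separately.

\paragraph{Upper bound.} We show that w.h.p.\ $M(\ker A)<\overline M+6\eps$.

\emph{Step 1: the Gaussian loss is bounded below.} We claim that there is $\gamma=\gamma(\eps,\delta)>0$ such that
\begin{equation}\label{eq:gl}
\E L_1(G;T,y)\ge\gamma/2
\end{equation}
for every $y$ and every nonempty $T\subset\Gamma$ on which $F\ge\overline M+2\eps$. It is important that $\gamma$ does not depend on $\theta$ or $\eta$.

For $I\subset[m]$, let $Q_I$ be the orthogonal projection onto the orthogonal complement of $\operatorname{span}\{y,\ e_i:i\in I\}$. Suppose that $L_1(G;T,y)\le\gamma$, with minimizer $v$, and let $I=\{i:|(Gv-y)_i|>1\}$. Then $|I|\le2\gamma N$. Since $t^2\le2\psi(t)$ for $|t|\le1$,
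\[
|Q_IGv|_2\le|(Gv-y)_{I^c}|_2\le\sqrt{2\gamma}.
\]
If the singular values of $G$ are at least $c_2$, then so are the nonzero singular values of $Q_IG$. In that case $v$ is within $|\cdot|_2$-distance $\sqrt{2\gamma}/c_2$ of $\ker Q_IG$. For small $\gamma$, \eqref{eq:lip} gives $M(\ker Q_IG)>\overline M+\eps$.

For fixed $I$, the subspace $\ker Q_IG$ is uniformly distributed, of codimension $m-k$ with $k\le2\gamma N+1$. Lemma~\ref{lem:haar} and a union bound over $I$ show that
\[
\Pro(L_1(G;T,y)\le\gamma)\le o(1)+(e/2\gamma)^{2\gamma N}e^{-\gamma_0N}.
\]
This tends to $0$ if $\gamma$ is small, which proves \eqref{eq:gl}.

\emph{Step 2: transfer to $B$.} By Lemma~\ref{lem:lind}, $\E L_1(B;T,y)\ge3\gamma/8$ for large $N$. Changing one row of $B$ changes $L_1$ by at most $1/N$. The bounded differences inequality gives
\begin{equation}\label{eq:conc}
\Pro\big(L_1(B;T,y)\le\gamma/4\big)\le e^{-\gamma^2N/32}.
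\end{equation}

\emph{Step 3: a union bound over the large coordinates.} Fix $\eta=\min\{\eps,\gamma/28\}$. Let $\theta$ be small and $k=\lceil\theta N\rceil$. For $I\subset[m]$ and $J\subset[N]$ of size $k$, put
\[
T_J=\{v\in\Gamma:v_J=0,\ F(v)\ge\overline M+2\eps\},\qquad V_{I,J}=\operatorname{range}(B_J)+\operatorname{span}\{\one,\ e_i:i\in I\}.
\]
We have $\dim V_{I,J}\le3\theta N$. Hence $\{y\in V_{I,J}:|y|_1\le6/\theta\}$ has an $\eta$-net $\mathcal N_{I,J}$ for $|\cdot|_1$ with at most $(1+12/(\theta\eta))^{3\theta N}$ points.

The net depends only on $B_J$, while the function $L_1(B;T_J,\cdot)$ depends only on the other columns. So \eqref{eq:conc} applies conditionally on $B_J$. For small $\theta$,
\[
\binom Nk^2\Big(1+\frac{12}{\theta\eta}\Big)^{3\theta N}e^{-\gamma^2N/32}\to0 .
\]
Consequently, w.h.p.,
\begin{equation}\label{eq:all}
L_1(B;T_J,y)>\gamma/4\quad\text{for all $I,J$ with $T_J\ne\emptyset$ and all }y\in\mathcal N_{I,J}.
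\end{equation}

\emph{Step 4: conclusion.} Assume \eqref{eq:all}, the conclusions of Lemmas~\ref{lem:op} and~\ref{lem:qp}, and $|I_0|\le k$. Suppose that $v\in\ker A$ has $|v|_1\le1$ and $F(v)\ge\overline M+6\eps$. Let $J$ index its $k$ largest entries, so that $\|v_{J^c}\|_\infty\le1/\theta$. By Lemma~\ref{lem:qp}(a) and \eqref{eq:qn},
\[
|v_J|_1\le\frac CN\sum_{l\le k}(N/l)^{2/3}\le C\theta^{1/3}\le\eps,
\]
provided $\theta$ was chosen small enough. Round the entries of $v_{J^c}$ towards zero to obtain $v'\in\Gamma$. Then $|v-v'|_1\le2\eps$, so $v'\in T_J$.

Choose $I\supset I_0$ of size $k$. By \eqref{eq:dec} and $Av=0$,
\[
Bv_{J^c}=-Bv_J-\nu_N\langle\one,v\rangle\one-Rv\in V_{I,J}.
\]
Also $|Bv_{J^c}|_1\le6/\theta$, so some $y\in\mathcal N_{I,J}$ is within $\eta$ of $Bv_{J^c}$. Therefore
\[
L_1(B;T_J,y)\le|Bv'-y|_1\le6\eta+\eta\le\gamma/4,
\]
which contradicts \eqref{eq:all}.

\paragraph{Lower bound.} We show that w.h.p.\ $M(\ker A)\ge\overline M-3\eps$. Choose new small parameters $\theta,\eta$ with $4K_0\sqrt\theta+2\eta\le\eps$, and put
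\[
k=\lceil\theta N\rceil,\qquad \omega=3\eta+5K_0\sqrt{\theta\log(e/\theta)} .
\]
Condition on $\Omega$. This does not affect $B$, and we may assume $|J_0|\le k$. Let
\[
T=\{v\in\Gamma:\ v_{J_0}=0,\ |v|_2\le K_0,\ F(v)\ge\overline M-2\eps\},\qquad D=\min_{v\in T}|Gv|_2 .
\]

\emph{Step 1: the Gaussian problem does not need large coordinates.} We claim that $T\ne\emptyset$ and $\E D\le\omega$. For $J\supset J_0$ of size $2k$, let $Q_J$ be the orthogonal projection onto $\operatorname{range}(G_J)^\perp$. Put
\[
T_J=\{v\in T:v_J=0\},\qquad D_J=\min_{v\in T_J}|Q_JGv|_2 .
\]
By Lemma~\ref{lem:haar} and \eqref{eq:kashin}, w.h.p.\ there is $v\in\ker G$ with $|v|_1\le1$, $|v|_2\le K_0$ and $F(v)\ge\overline M-\eps$. Let $J$ contain $J_0$ and the positions of the $k$ largest entries of $v$. Then $|v_J|_1\le2K_0\sqrt\theta$ by the Cauchy--Schwarz inequality. Rounding $v_{J^c}$ towards zero gives a point $v'\in T_J$. Since $Q_JGv_{J^c}=0$ and w.h.p.\ $G$ has norm at most $3$, we conclude that
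\begin{equation}\label{eq:DJ}
\text{w.h.p.\ there is $J$ with $T_J\neq\emptyset$ and }D_J\le3\eta .
\end{equation}

Now fix any $J$ with $T_J\ne\emptyset$ and condition on $G_J$. The matrices $Q_JG_{J^c}$ and $(\mathrm{Id}-Q_J)G_{J^c}$ are independent, and a minimizer for $D_J$ depends only on the first. Evaluating $|Gv|_2$ at this minimizer gives
\[
\E D\le\E\min_{v\in T_J}|Gv|_2\le\E[D_J\mid G_J]+K_0\sqrt{2k/N}.
\]
Here we used that the minimum over $T_J$ is independent of $G_J$.

The function $D_J$ of $G_{J^c}$ is $K_0$-Lipschitz for $\|\cdot\|_{HS}$. By Gaussian concentration, it falls below its conditional mean by more than $t$ with probability at most $\exp(-Nt^2/(2K_0^2))$. Take $t=3K_0\sqrt{\theta\log(e/\theta)}$ and a union bound over the at most $\binom N{2k}$ sets $J$. We find that w.h.p.\ $D_J\ge\E D-5K_0\sqrt{\theta\log(e/\theta)}$ for all $J$. Together with \eqref{eq:DJ}, this proves the claim.

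\emph{Step 2: the residual is flat.} Gaussian concentration gives $(\E D^4)^{1/4}\le\omega+o(1)$. Let $\hat v$ be the first minimizer for $D$ in a fixed ordering of $T$. It is a function of $G^TG$, so the law of $G\hat v$ is rotation invariant. Hence
\[
\E L_2(G;T)\le\E|G\hat v|_4^4=\frac{3N}{m+2}\,\E D^4\le\frac{4\omega^4}\delta .
\]

\emph{Step 3: transfer and correction.} By Lemma~\ref{lem:lind}, $\E L_2(B;T)\le5\omega^4/\delta$ for large $N$, uniformly in $J_0$. By Markov's inequality, with probability at least $1-5\omega^2/\delta$ there is $v\in T$ with $|Bv|_4\le\sqrt\omega$. Since $v$ vanishes on $J_0$, we have $Rv=0$, and so
\[
|Av|_4\le\sqrt\omega+N|\nu_N|K_0\le2\sqrt\omega .
\]
On the event of Lemma~\ref{lem:qp}(b) there is $z$ with $Az=Av$ and $|z|_1\le C\sqrt\omega$. Then $v-z\in\ker A$. Removing the conditioning on $\Omega$, we obtain
\[
\Pro\big(M(\ker A)\ge\overline M-2\eps-2C\sqrt\omega\big)\ge1-5\omega^2/\delta-o(1).
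\]
As $\omega$ can be made arbitrarily small, the lower bound follows. \qed

\subsection{Proof of Corollary~\ref{cor:thresholds}}\label{sec:proofcor}
(a) Let $\chi=\sign x$ have support $S$. By Theorem~\ref{thm:univ}, it suffices to prove Theorem~\ref{thm:gauss}(a) with a margin. That is, we need $c>0$ such that w.h.p.\ $\kappa_{\{\chi\}}(G)\le1/2-c$ if $\delta>\Psi(\rho)$, and $\kappa_{\{\chi\}}(G)\ge1/2+c$ if $\delta<\Psi(\rho)$. We repeat the standard computation \cite{Stojnic09,ALMT14} with this margin.

Let $g$ be a standard Gaussian vector in $\R^N$. Define $h_t$ to equal $g_j+t\chi_j$ on $S$ and $\sign(g_j)(|g_j|-t)_+$ off $S$. Then
\begin{equation}\label{eq:ht}
\langle g,v\rangle\le\langle h_t,v\rangle+t\,d_\chi(v)\quad\text{for all }v,
\end{equation}
with equality for $v=h_t$. Write $\Psi_t=\Psi_t(\rho)$ and $\Psi_t'$ for its derivative in $t$. By the law of large numbers, $\|h_t\|_2^2/N\to\Psi_t$ and $d_\chi(h_t)/N\to-\Psi_t'/2$. The function $t\mapsto\Psi_t$ is strictly convex, with minimizer $t_*>0$.

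Suppose that $\delta>\Psi(\rho)$. By \eqref{eq:ht}, the set of Euclidean unit vectors with $d_\chi(v)\le2c\|v\|_1$ has Gaussian width at most $\big(\sqrt{\Psi(\rho)}+2ct_*+o(1)\big)\sqrt N$. For small $c$ this is at most $(1-c)\sqrt m$. By Gordon's escape theorem \cite{Gordon88}, $\ker G$ then misses this set w.h.p., which means $\kappa_{\{\chi\}}(G)\le1/2-c$.

Suppose that $\delta<\Psi(\rho)$. For $t>t_*$ and small $c=c(t)$, the vector $h_t$ lies w.h.p.\ in the convex cone $\mathcal C=\{v:d_\chi(v)+2c\|v\|_1\le0\}$. Moreover, by \eqref{eq:ht},
\[
\frac{\langle g,h_t\rangle}{\sqrt N\,\|h_t\|_2}\to\frac{\Psi_t-t\Psi_t'/2}{\sqrt{\Psi_t}},
\]
which exceeds $\sqrt\delta$ if $t$ is close to $t_*$. So the statistical dimension $\E\big(\sup_{v\in\mathcal C,\|v\|_2\le1}\langle g,v\rangle\big)^2$ of $\mathcal C$ exceeds $m$ by a fixed multiple of $N$. By \cite[Theorem I]{ALMT14}, such a cone meets $\ker G$ nontrivially w.h.p. This means $\kappa_{\{\chi\}}(G)\ge1/2+c$.

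(b) For every vector $v$ we have $\sum_{l>s+k}v_l^*\le(1-k/N)\sum_{l>s}v_l^*$. Hence
\[
1-\kappa_{s+k}\le(1-k/N)(1-\kappa_s).
\]
Let $k=\lceil\eps N\rceil$ and take expectations for $G$. By the definition of $s_N$,
\begin{equation}\label{eq:margin}
\E\kappa_{s_N-k}(G)\le\frac{1-\eps}2,\qquad \E\kappa_{s_N+1+k}(G)\ge\frac{1+\eps}2,
\end{equation}
whenever the indices lie between $0$ and $N$. Theorem~\ref{thm:univ} now gives $|s(A)-s_N|\le k$ w.h.p. The same holds for $G$, and $s(G)$ is of order $N$ by Theorem~\ref{thm:gauss}(b). \qed

\subsection{Proof of Theorem~\ref{thm:converse} and Corollary~\ref{cor:class}}
The idea is that most rows of $A$ contain one very large entry, and that the columns carrying these entries represent $Ax$ more cheaply than $x$ does. In this subsection $A$ is not normalized.

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Since \eqref{eq:levy} fails, there are a constant $\Lambda$ and a sequence $t\to\infty$ along which $p=\Pro(|X|>t)>0$ and
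\[
\E X^21_{\{|X|\le t\}}\le\Lambda t^2p .
\]
Put $\lambda=\log(1/\delta)$, $N=\lfloor\lambda/p\rfloor$ and $S=[s]$. Then $mp\le\delta\lambda$. Throughout, $\delta$ is small in terms of $\Lambda$.

Call an entry a \emph{spike} if it exceeds $t$ in absolute value. Call a column outside $S$ a \emph{pivot} for row $i$ if its only spike is in row $i$. A given row has no pivot with probability
\[
\big(1-p(1-p)^{m-1}\big)^{N-s}\to\exp\big(-\lambda(1-\delta^{4/3})e^{-\delta\lambda}\big)<\sqrt\delta .
\]
Changing one column changes the number of such rows by at most one, so w.h.p.\ there are at most $2\sqrt\delta\,m$ of them. Choose the first pivot of every other row, and let $J$ be the set of chosen columns. Let $S'$ be the set of columns in $S$ without spikes. With high probability,
\[
|J|\ge(1-2\sqrt\delta)m,\qquad |S'|\ge(1-2\delta\lambda)s .
\]

Let $W$ be the matrix $A_{S'\cup J}$ with its spikes set to zero. Given the positions of the spikes, its at most $2m^2$ entries are independent, bounded by $t$, and have second moment at most $\Lambda t^2p/(1-p)$. By Chebyshev's inequality, w.h.p.\ $\|W\|_{HS}^2\le4\Lambda\delta\lambda mt^2$. On the orthogonal complement of the first $\lceil s/8\rceil$ right singular vectors of $W$ we therefore have
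\[
\|Wv\|_2\le\alpha t\|v\|_2,\qquad \alpha^2=32\Lambda\delta\lambda m/s\le1/4 .
\]
Let $E$ be the set of vectors in this complement, extended by zeros to $\R^N$, that satisfy $Av=0$. Then
\[
\dim E\ge|S'|+|J|-m-\lceil s/8\rceil\ge3s/4 .
\]

The spikes of the columns in $J$ lie in distinct rows. So $Av=0$ implies $t\|v_J\|_2\le\|Wv\|_2\le\alpha t\|v\|_2$, and hence
\[
\|v_J\|_2\le2\alpha\|v_S\|_2\qquad\text{for }v\in E .
\]
In particular, $v\mapsto v_S$ is injective on $E$, and its image $E'\subset\R^S$ has dimension at least $3s/4$.

Let $\chi$ be the random sign pattern and $P$ the orthogonal projection onto $E'$. Given $A$, the variable $\|P\chi\|_2^2$ has mean $\dim E'$ and variance at most $2s$, so it is at least $s/2$ w.h.p. Choose $v\in E$ with $v_S=P\chi$. Then
\[
d_\chi(v)=\|v_J\|_1-\|v_S\|_2^2\le\big(2\alpha\sqrt m-\sqrt{s/2}\big)\|v_S\|_2 .
\]
This is negative, because $256\Lambda\delta\lambda<(s/m)^2$ for small $\delta$. So the vector is not recovered.
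\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:class}]
Theorem~\ref{thm:univ} is the implication (i)$\Rightarrow$(ii). Section~\ref{sec:proofcor} derives (iii) and (iv) from (ii), and (iv) implies (v) by Theorem~\ref{thm:gauss}(b).

Suppose that (i) fails. Then Theorem~\ref{thm:converse} contradicts (v), since $\delta^{1/3}\log(e/\delta)\to0$ as $\delta\to0$. By averaging, it also yields deterministic sign patterns with $s/N\to\rho=\delta^{4/3}$ that are w.h.p.\ not recovered. Taking $t^2=2\log(1/\rho)$ in \eqref{eq:Psi} and using $\E(|g|-t)_+^2\le e^{-t^2/2}$ gives $\Psi(\rho)\le2\rho\log(e/\rho)$. This is less than $\delta$ for small $\delta$, so (iii) fails as well.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:robust}}
The normalizations in the theorem differ from that of Lemma~\ref{lem:trunc} by bounded factors, so we may use the latter. By Theorem~\ref{thm:univ} there is $c>0$ such that w.h.p.\ $\kappa_\cS(A)\le1/2-c$. Then $d_\chi(v)\ge2c\|v\|_1$ for all $v\in\ker A$ and $\chi\in\cS$. We also assume the conclusions of Lemma~\ref{lem:qp}.

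Given $x$ and $w$, let $\hat x=\Delta(Ax+w)$ and choose $z$ with $Az=w$ as in Lemma~\ref{lem:qp}(b). Then $v=x+z-\hat x$ lies in $\ker A$. Let $x'$ have sign pattern $\chi\in\cS$, and put $u=x-x'+z$. Since $x+z=x'+u$ is feasible in \eqref{eq:bp}, inequality \eqref{eq:descent} gives
\[
\|x'\|_1+\|u\|_1\ge\|\hat x\|_1=\|x'-v+u\|_1\ge\|x'\|_1+2c\|v\|_1-\|u\|_1 .
\]
Taking the infimum over $x'$, we obtain
\[
\|v\|_1\le c^{-1}\big(\sigma_\cS(x)_1+\|z\|_1\big).
\]
Now $x-\hat x=v-z$ and $\|z\|_1\le N|z|_2\le CN^{3/4}\|w\|_4$, which proves (b).

If the variance is finite, Lemma~\ref{lem:qp} gives $\|v\|_2\le C\|v\|_1/\sqrt N$ and $\|z\|_1/\sqrt N\le\|z\|_2\le C\|w\|_2$. This proves (a).

Finally, the hypothesis of the theorem holds for $s\le s_N-\eps N$ by \eqref{eq:margin}. For a single pattern with $\delta>\Psi(\rho)$, it holds by the proof of Corollary~\ref{cor:thresholds}(a), since $0\le\kappa_{\{\chi\}}\le1$. \qed

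\begin{thebibliography}{99}\small

\bibitem{ALMT14} D.~Amelunxen, M.~Lotz, M.~B. McCoy and J.~A. Tropp. Living on the edge: phase transitions in convex programs with random data. \emph{Inf. Inference} 3 (2014), 224--294.

\bibitem{BS10} Z.~Bai and J.~W. Silverstein. \emph{Spectral Analysis of Large Dimensional Random Matrices}, 2nd ed. Springer, 2010.

\bibitem{BLM15} M.~Bayati, M.~Lelarge and A.~Montanari. Universality in polytope phase transitions and message passing algorithms. \emph{Ann. Appl. Probab.} 25 (2015), 753--822.

\bibitem{BGT} N.~H. Bingham, C.~M. Goldie and J.~L. Teugels. \emph{Regular Variation}. Cambridge University Press, 1987.

\bibitem{BLM13} S.~Boucheron, G.~Lugosi and P.~Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.

\bibitem{Cha06} S.~Chatterjee. A generalization of the Lindeberg principle. \emph{Ann. Probab.} 34 (2006), 2061--2076.

\bibitem{DPW09} R.~DeVore, G.~Petrova and P.~Wojtaszczyk. Instance-optimality in probability with an $\ell_1$-minimization decoder. \emph{Appl. Comput. Harmon. Anal.} 27 (2009), 275--288.

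\bibitem{DLR18} S.~Dirksen, G.~Lecu\'e and H.~Rauhut. On the gap between restricted isometry properties and sparse recovery conditions. \emph{IEEE Trans. Inform. Theory} 64 (2018), 5478--5487.

\bibitem{Donoho06} D.~L. Donoho. High-dimensional centrally symmetric polytopes with neighborliness proportional to dimension. \emph{Discrete Comput. Geom.} 35 (2006), 617--652.

\bibitem{DT09a} D.~L. Donoho and J.~Tanner. Counting faces of randomly projected polytopes when the projection radically lowers dimension. \emph{J. Amer. Math. Soc.} 22 (2009), 1--53.

\bibitem{DT09b} D.~L. Donoho and J.~Tanner. Observed universality of phase transitions in high-dimensional geometry, with implications for modern data analysis and signal processing. \emph{Philos. Trans. R. Soc. A} 367 (2009), 4273--4293.

\bibitem{Feller} W.~Feller. \emph{An Introduction to Probability Theory and its Applications}, Vol.~II, 2nd ed. Wiley, 1971.

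\bibitem{Gordon88} Y.~Gordon. On Milman's inequality and random subspaces which escape through a mesh in $\R^n$. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 1317, Springer, 1988, 84--106.

\bibitem{GKKMR22} O.~Gu\'edon, F.~Krahmer, C.~K\"ummerle, S.~Mendelson and H.~Rauhut. On the geometry of polytopes generated by heavy-tailed random vectors. \emph{Commun. Contemp. Math.} 24 (2022). arXiv:1907.07258.

\bibitem{GLT20} O.~Gu\'edon, A.~E. Litvak and K.~Tatarko. Random polytopes obtained by matrices with heavy-tailed entries. \emph{Commun. Contemp. Math.} 22 (2020). arXiv:1811.12007.

\bibitem{HS23} Q.~Han and Y.~Shen. Universality of regularized regression estimators in high dimensions. \emph{Ann. Statist.} 51 (2023), 1799--1823.

\bibitem{Kallenberg} O.~Kallenberg. \emph{Foundations of Modern Probability}, 2nd ed. Springer, 2002.

\bibitem{KM11} S.~B. Korada and A.~Montanari. Applications of the Lindeberg principle in communications and statistical learning. \emph{IEEE Trans. Inform. Theory} 57 (2011), 2440--2450.

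\bibitem{KKR18} F.~Krahmer, C.~K\"ummerle and H.~Rauhut. A quotient property for matrices with heavy-tailed entries and its application to noise-blind compressed sensing. arXiv:1806.04261, 2018.

\bibitem{LM17} G.~Lecu\'e and S.~Mendelson. Sparse recovery under weak moment assumptions. \emph{J. Eur. Math. Soc.} 19 (2017), 881--904. arXiv:1401.2188.

\bibitem{LT91} M.~Ledoux and M.~Talagrand. \emph{Probability in Banach Spaces}. Springer, 1991.

\bibitem{Meckes19} E.~S. Meckes. \emph{The Random Matrix Theory of the Classical Compact Groups}. Cambridge University Press, 2019.

\bibitem{MS22} A.~Montanari and B.~Saeed. Universality of empirical risk minimization. In \emph{Conference on Learning Theory}, 2022.

\bibitem{OT18} S.~Oymak and J.~A. Tropp. Universality laws for randomized dimension reduction, with applications. \emph{Inf. Inference} 7 (2018), 337--446.

\bibitem{Pisier89} G.~Pisier. \emph{The Volume of Convex Bodies and Banach Space Geometry}. Cambridge University Press, 1989.

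\bibitem{Stojnic09} M.~Stojnic. Various thresholds for $\ell_1$-optimization in compressed sensing. arXiv:0907.3666, 2009.

\bibitem{Tik15} K.~Tikhomirov. The limit of the smallest singular value of random matrices with i.i.d.\ entries. \emph{Adv. Math.} 284 (2015), 1--20.

\bibitem{Woj10} P.~Wojtaszczyk. Stability and instance optimality for Gaussian measurements in compressed sensing. \emph{Found. Comput. Math.} 10 (2010), 1--13.

\end{thebibliography}
\end{document}
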